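\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ess}{\mathrm{ess}}
\title{The singularity conjecture in real rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

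\begin{document}

\begin{abstract}
Let $X$ be a real, complex, quaternionic or octonionic hyperbolic space. We prove that a finitely supported random walk generating a nonelementary discrete group of isometries of $X$ always has singular hitting measure. This settles the singularity conjecture of Kaimanovich and Le Prince in real rank one. The theorem includes the cocompact lattices of $\mathrm{Sp}(n,1)$ and $F_{4(-20)}$, where property (T) excludes the codimension-one subgroups and the families of characters used in earlier proofs. Starting from a discrete series representation and a Fredholm alternative for the geodesic flow over the group von Neumann algebra, we show that nonsingularity would produce an $\ell^2$-kernel for a finite-dimensional nonunitary twist of the Laplacian of the walk. A theorem of Boschheidgen and Jaikin-Zapirain on twisted $L^2$-Betti numbers forbids such a kernel.
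\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a symmetric space of noncompact type and rank one, that is, a real, complex or quaternionic hyperbolic $n$-space with $n\geq2$, or the octonionic hyperbolic plane. Scale the metric so that the maximal sectional curvature is $-1$. The volume entropy $Q$ of $X$ is then $n-1$, $2n$, $4n+2$ or $22$, respectively. Consider a finitely supported probability measure $\mu$ on $\Isom(X)$ such that the group $\Gamma$ generated by $\supp\mu$ is discrete and nonelementary. For a base point $o\in X$ and independent increments $g_i$ of law $\mu$, the points $g_1\cdots g_mo$ almost surely have a limit in $\partial X$. The law $\nu$ of this limit is the {\em hitting measure}. It has no atoms, and no other probability measure on $\partial X$ is $\mu$-stationary; see Maher--Tiozzo \cite[Theorem~1.1]{MT18}. We write $\lambda$ for the visual probability measure at $o$, which represents the Lebesgue class.

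Furstenberg \cite{Fur71} showed that a lattice carries random walks of infinite support whose hitting measure is absolutely continuous. Finitely supported examples exist on dense subgroups, by B\'ar\'any--Pollicott--Simon \cite{BPS12} and Bourgain \cite{Bou12}. The {\em singularity conjecture} of Kaimanovich--Le Prince \cite{KLP11}, in its accepted form, asserts that finite support and discreteness together force $\nu\perp\lambda$. We prove it in rank one.

\begin{theorem}\label{thm:main}
Let $X$ be a rank one symmetric space of noncompact type, and let $\mu$ be a finitely supported probability measure on $\Isom(X)$ whose support generates a nonelementary discrete group. Then the hitting measure of $\mu$ and the Lebesgue measure on $\partial X$ are mutually singular.
\end{theorem}

No symmetry is required of $\mu$. Nor do we require that $\mu$ be {\em admissible}, which would mean that its support generates $\Gamma$ as a semigroup.

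The conjecture is hardest for cocompact lattices. For nonuniform lattices, singularity was proved by Guivarc'h--Le Jan \cite{GLJ93}, Gekhtman--Tiozzo \cite{GT} and Randecker--Tiozzo \cite{RT21}, and groups of infinite covolume were treated by Kim--Zimmer \cite{KZ25}. Cocompact Fuchsian groups were settled recently, and independently, by B\'enard \cite{Benard26} and Kosenko--Tiozzo \cite{KT}. Bogachev \cite{Bog26} then proved the conjecture for admissible measures on cocompact lattices of $\Isom(\HH^n_\RR)$ that contain a convex cocompact codimension-one subgroup. These include all cocompact Kleinian groups and all cubulated cocompact lattices. As far as we know, the conjecture had not been established for any cocompact lattice acting on a complex, quaternionic or octonionic hyperbolic space.

The proofs in \cite{KT,Bog26} cut the group along a codimension-one subgroup, and the proof in \cite{Benard26} varies a character over a torus of positive dimension. Lattices in $\mathrm{Sp}(n,1)$, $n\geq2$, and in $F_{4(-20)}$ have Kazhdan's property (T). Hence they have no codimension-one subgroups, by Niblo--Roller \cite{NR98}, and each of their finite-index subgroups has only finitely many characters. These lattices are the main new case of the theorem, which we restate in the language of Lie groups.

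\begin{corollary}\label{cor:lie}
Let $G$ be a connected simple Lie group of real rank one with finite center, for instance $\mathrm{Sp}(n,1)$ or $F_{4(-20)}$, and let $P<G$ be a minimal parabolic subgroup. If a probability measure on $G$ has finite support generating a Zariski dense discrete subgroup, then its stationary measure on $G/P$ is singular.
\end{corollary}

Let $h$ and $\ell$ denote the asymptotic entropy of the walk and its drift in $X$. Blach\`ere--Ha\"issinsky--Mathieu \cite{BHM11} and Gekhtman--Tiozzo \cite{GT} characterized the case of equality in Guivarc'h's inequality $h\leq Q\ell$. Their work converts singularity into a drop of dimension.

\begin{corollary}\label{cor:dimension}
Let $\Gamma<\Isom(X)$ be a lattice and let $\mu$ be a finitely supported admissible probability measure on $\Gamma$. Then $h<Q\ell$. In the visual metric, the Hausdorff dimension of $\nu$ is strictly smaller than that of $\partial X$.
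\end{corollary}

\subsection*{Line of argument and organization}
Suppose that $\nu$ is not singular. As in Kosenko--Tiozzo \cite{KT}, the first step is to identify the current of the walk with the Liouville current. We then use a finite-dimensional nonunitary representation $V$ of $\Isom(X)$ and look for a $\mu$-harmonic function $h:\Gamma\to V$ with
\begin{equation}\label{eq:goal}
0<\sum_{x\in\Gamma}|x^{-1}h(x)|^2<\infty.
\end{equation}
For finitely supported $\mu$ there is no such function, because twisting an element of the group ring by $V$ cannot create an $\ell^2$-kernel. This was proved by Boschheidgen--Jaikin-Zapirain \cite{BJZ}, in answer to a question of L\"uck. The Laplacian of $X$ behaves differently. When $\Isom(X)$ has a discrete series, certain vector-valued functions on $\partial X$ have Poisson integrals that are square-integrable in the twisted sense.

One would like to integrate these boundary functions against the measures $x\nu$. This does not give \eqref{eq:goal}, since the decay comes from cancellation and the density of $\nu$ may be very irregular. We argue by duality instead. We build a Hilbert $\Gamma$-module of distributions on the unit tangent bundle, with a norm adapted to the measures $x\nu$. The discrete series gives a bounded functional on this module that is invariant under the geodesic flow. A Fredholm alternative for von Neumann dimension then gives an invariant vector, and the invariant vector gives $h$. The last step gains only one derivative. It therefore requires that the norm of $g$ on $V$ grow no faster than $e^{(Q/2+1)d(o,go)}$, and the discrete series is available at exactly this rate.

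The module is modeled on the anisotropic spaces of hyperbolic dynamics; see Blank--Keller--Liverani \cite{BKL02} and Baladi--Tsujii \cite{BT07}. The relation between boundary distributions, discrete series and resonances of the geodesic flow is familiar from Flaminio--Forni \cite{FF03}, Dyatlov--Faure--Guillarmou \cite{DFG15} and Guillarmou--Hilgert--Weich \cite{GHW18}. Von Neumann dimension was introduced into the singularity problem by Bogachev \cite{Bog26}, and B\'enard \cite{Benard26} used the algebraic nature of twists of a finitely supported measure.

Real hyperbolic spaces of odd dimension have no discrete series. We treat all real hyperbolic spaces by a short separate argument, which averages Bogachev's dimension count over all hyperplanes.

Section~\ref{sec:current} identifies the current and derives the estimates on the walk that we need. Section~\ref{sec:series} constructs the representation $V$ and the boundary function. The invariant vector is produced in Section~\ref{sec:fredholm} and shown to vanish in Section~\ref{sec:vanishing}. Section~\ref{sec:real} deals with real hyperbolic spaces, and Section~\ref{sec:proofs} assembles the proofs.

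\section{The boundary current and first-entrance decompositions}\label{sec:current}

Put $B=\partial X$ and $\overline X=X\cup B$, and let $SX$ be the unit tangent bundle, with geodesic flow $\varphi_t$. We regard $B$ as the unit sphere in $T_oX$ and write $\dist$ for its round metric. Inside a distance or a Gromov product, an isometry $g$ stands for the point $go$. Put $|g|=d(o,go)$ and $L=\max_{g\in\supp\mu}|g|$. The letter $C$ denotes constants that may change from line to line. By discreteness, every ball of radius $r$ in $X$ contains $go$ for at most $Ce^{Qr}$ elements $g\in\Gamma$.

The Gromov product $(y|z)_p$ extends to a continuous function of $(y,z)\in\overline X\times\overline X$ with values in $[0,\infty]$. It is $1$-Lipschitz in the base point and in each argument lying in $X$. We omit the base point when it is $o$. Fix $\delta\geq1$ such that $(x|z)_p\geq\min\{(x|y)_p,(y|z)_p\}-\delta$ always holds. Applying this inequality first at $o$ and then at $p$, and using $(z|p)_o+(z|o)_p=d(o,p)$, we obtain for $z\in\overline X$ and $\xi\in B$
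\begin{equation}\label{eq:gromov}
\left.\begin{gathered}(o|\xi)_p\leq r,\quad (z|\xi)\leq r',\\ d(o,p)>r+r'+2\delta\end{gathered}\right\}
\quad\Longrightarrow\quad (z|p)\leq r'+\delta,\quad (z|\xi)_p\leq r+\delta.
\end{equation}
The visual measures and the $\Isom(X)$-invariant Liouville current are given by
\begin{equation}\label{eq:visual}
\frac{d(g\lambda)}{d\lambda}(\xi)=e^{2Q(g|\xi)-Q|g|},\qquad
d\cL(\eta,\xi)=e^{2Q(\eta|\xi)}\,d\lambda(\eta)\,d\lambda(\xi).
\end{equation}
The last density is smooth off the diagonal.

\begin{lemma}\label{lem:contraction}
Fix $r>0$. For $g\in\Isom(X)$, put $B_g=\{\xi\in B:(g^{-1}|\xi)\leq r\}$. Then $gB_g$ has diameter $O(e^{-|g|})$. On $B_g$, each derivative of positive order of the map $g:B\to B\subset T_oX$ is $O(e^{-|g|})$, and each derivative of the function $\xi\mapsto(g^{-1}|\xi)$ is $O(1)$. The constants do not depend on $g$.
\end{lemma}

\begin{proof}
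By the Cartan decomposition, we may assume that $g$ is a transvection of length $t$ along a fixed geodesic through $o$, and by compactness that $t$ is large. In exponential horospherical coordinates on the complement of the repelling fixed point, $B_g$ lies in a fixed compact set and $g$ is a diagonal linear map with eigenvalues among $e^{-t},e^{-2t}$. This gives the first two assertions. If $\varrho$ is the smooth positive density of $\lambda$ in these coordinates, then \eqref{eq:visual} gives $e^{2Q(g^{-1}|\xi)}=\varrho(g\xi)/\varrho(\xi)$, and the third follows.
\end{proof}

\subsection*{The current of the walk}
We define the current by means of bilateral paths; compare Kaimanovich \cite{Kai94} and Sakamoto \cite[Section~3]{Sak26}. For admissible measures this is, up to normalization, the Na\"im current used in \cite{KT,Bog26}. The definition by paths needs no information on the Martin boundary.

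Let $\check\nu$ be the hitting measure of the reflected measure $g\mapsto\mu(g^{-1})$. Let $\PP_x$ be the law of the path $(x_m)_{m\in\mathbb Z}$ in $\Gamma$ with $x_0=x$ and independent increments $x_m^{-1}x_{m+1}$ of law $\mu$. Its limits $x_{-\infty}$ and $x_{+\infty}$ are independent, have laws $x\check\nu$ and $x\nu$, and are almost surely distinct. The measure $\MM=\sum_{x\in\Gamma}\PP_x$ is invariant under $\Gamma$ and under the time shift. The shift has a Borel fundamental domain, such as the set of paths that first attain their minimal distance to $o$ at time zero. Let $J$ be the image under $(x_{-\infty},x_{+\infty})$ of the restriction of $\MM$ to a fundamental domain. It does not depend on the domain, so it is $\Gamma$-invariant.

Let $A\subset\Gamma$, and consider the paths that have a first visit to $A$. Those for which this visit occurs at time zero form a fundamental domain for them. Hence
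\begin{equation}\label{eq:entrance}
J\geq\sum_{a\in A}\alpha_a\otimes a\nu,\qquad
\alpha_a=\PP_a(x_{-\infty}\in\cdot\,,\ x_m\notin A\text{ for }m<0)\leq a\check\nu.
\end{equation}
Equality holds on any set of pairs $(\eta,\xi)$ such that every path from $\eta$ to $\xi$ has a first visit to $A$. For $A=\{e\}$, the Markov property gives $\alpha_e=q\check\nu$, where $q>0$ is the escape probability of the reflected walk. Thus
\begin{equation}\label{eq:lower}
J\geq q\,\check\nu\otimes\nu.
\end{equation}

We shall use the following {\em walls}. For $p\in X$, $\zeta\in B$ and $r>0$, put
\begin{equation}\label{eq:wall}
\begin{gathered}
\Omega_-=\{z\in\overline X:(z|\zeta)_p\leq r\},\qquad
\Omega_+=\{\xi\in B:(\xi|\zeta)_p>r+4\delta+L\},\\
A=\{a\in\Gamma:r+2\delta\leq(a|\zeta)_p\leq r+2\delta+L\}.
\end{gathered}
\end{equation}
One step of the walk changes $(\,\cdot\,|\zeta)_p$ by at most $L$. Therefore a one-sided or bilateral path from $\Omega_-$ to $\Omega_+$ has a first visit to $A$. Hyperbolicity gives
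\begin{equation}\label{eq:wall-product}
(a|z)_p\leq r+3\delta+L\qquad(a\in A,\ z\in\Omega_-\cup\Omega_+).
\end{equation}

Let $F(x,y)$ be the probability that the walk started at $x$ ever visits $y$.

\begin{proposition}\label{prop:current}
Suppose that $\nu$ is not singular. Then $J=c\cL$ for some $c>0$, the group $\Gamma$ is cocompact, and
\begin{equation}\label{eq:bounds}
\nu\leq C\lambda,\qquad\check\nu\leq C\lambda,\qquad F(x,y)\leq Ce^{-Qd(x,y)}.
\end{equation}
\end{proposition}

\begin{proof}
The measure $J\otimes dt$ on $SX$ induces a flow-invariant measure $m_J$ on $\Gamma\backslash SX$. Given a bilateral path, let $I_m$ be the segment of the geodesic $(x_{-\infty},x_{+\infty})$ between the projections of $x_m$ and $x_{m+1}$. These segments cover the geodesic and have length at most $L$. So for $f\geq0$ on $SX$,
$$
\int f\,dJ\,dt\leq\int\!\!\int_{I_0}f\,dt\,d\MM
=\int\!\!\int_{I_0}\sum_{x\in\Gamma}f\circ x\,dt\,d\PP_e
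\leq L\sup\sum_{x\in\Gamma}f\circ x.
$$
Thus $m_J$ is finite. It is ergodic, because a $\Gamma$-invariant set of geodesics determines a shift-invariant event for the increments.

Let $f\in C_c(\Gamma\backslash SX)$. With respect to Liouville measure, the forward time averages of $f$ converge almost everywhere to its projection onto the flow-invariant $L^2$-functions. These functions are constant, by the Mautner phenomenon. So the limit $\bar f$ is the mean of $f$ if the volume is finite, and zero otherwise. The limit of the averages depends only on the forward endpoint of the orbit, because $f$ is uniformly continuous. Hence it equals $\bar f$ for all forward endpoints in a $\lambda$-conull set. This set has positive $\nu$-measure. By \eqref{eq:lower} and the ergodic theorem, the mean of $f$ for $m_J$ is $\bar f$. As $f$ is arbitrary, the volume is finite and $J=c\cL$.

Now \eqref{eq:lower} reads $q\,\check\nu\otimes\nu\leq c\cL$. Each point of $B$ has a closed neighborhood disjoint from some closed set of positive $\check\nu$-measure, and on that neighborhood $\nu\leq C\lambda$. Compactness gives the first bound in \eqref{eq:bounds}, and the second is proved in the same way. By the first bound there is $r$ such that, for all $y\in\Gamma$, the set $S=\{\xi:(o|\xi)_y\leq r\}$ satisfies $y\nu(S)\geq1/2$. By \eqref{eq:visual}, $\lambda(S)\leq Ce^{-Q|y|}$. Since $\nu\geq F(e,y)\,y\nu$, the third bound follows.

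Finally, take the wall \eqref{eq:wall} with $r=1$ and arbitrary $p,\zeta$. The number $\cL((\Omega_-\cap B)\times\Omega_+)$ is positive and does not depend on $p$ or $\zeta$. By \eqref{eq:visual} and \eqref{eq:wall-product}, both $a\check\nu(\Omega_-)$ and $a\nu(\Omega_+)$ are at most $Ce^{-Qd(p,a)}$ for $a\in A$. The case of equality in \eqref{eq:entrance} then gives
$$
1\leq C\sum_{a\in\Gamma}e^{-2Qd(p,a)}\leq Ce^{-Qd(p,\Gamma o)}.
$$
So $d(p,\Gamma o)$ is bounded.
\end{proof}

\subsection*{Sweeping onto walls}
For $R>0$ and $z\in\Gamma$, choose a smooth function $\chi^R_z:B\to[0,1]$ that equals $1$ where $(z|\xi)\leq R$ and is supported where $(z|\xi)\leq R+1$. The sets $\{(z|\xi)\leq R\}$ and $\{(z|\xi)\geq R+1\}$ are disjoint and compact in $\overline X\times B$. We can therefore arrange that each derivative of $\chi_z^R$ is bounded uniformly in $z$.

\begin{lemma}\label{lem:sweep}
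Suppose that $\nu$ is not singular, and let $R>0$. There are $R'>0$, finitely many functions $\theta_i,\vartheta_i\in C^\infty(B)$, and numbers
$$
0\leq F_i(z,a)\leq Ce^{-Q|z|-Q|a|},\qquad 0\leq c_i(a)\leq Ce^{-Q|a|}\qquad(z,a\in\Gamma)
$$
such that
\begin{align}
\chi^R_z\,z\nu&=\chi^R_z\sum_i\theta_i\sum_{a\in\Gamma}F_i(z,a)\,\chi^{R'}_a\,a\nu,\label{eq:sweep}\\
\lambda&=\sum_i\vartheta_i\sum_{a\in\Gamma}c_i(a)\,\chi^{R'}_a\,a\nu.\label{eq:lebesgue}
\end{align}
\end{lemma}

\begin{proof}
Put $r=R+1+\delta$ and $R'=r+3\delta+L$. Choose finitely many walls $(\Omega_-^i,A^i,\Omega^i_+)$ as in \eqref{eq:wall}, with $p=o$, such that the open sets $\Omega_+^i$ cover $B$. Let $(\theta_i)$ be a subordinate partition of unity. By \eqref{eq:wall-product}, $\chi_a^{R'}=1$ on $\Omega^i_+$ for $a\in A^i$.

For $z\in\Omega^i_-$ and $a\in A^i$, let $F_i(z,a)$ be the probability that the walk from $z$ first enters $A^i$ at $a$. In all other cases put $F_i(z,a)=0$. The required bound follows from \eqref{eq:wall-product} and \eqref{eq:bounds}. If $\chi^R_z\theta_i$ is not identically zero, then $z\in\Omega_-^i$ by hyperbolicity. In that case the strong Markov property gives $z\nu=\sum_aF_i(z,a)\,a\nu$ on $\Omega^i_+$. This proves \eqref{eq:sweep}.

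Put $c_i(a)=\alpha_a(\Omega^i_-)$ for $a\in A^i$, with $\alpha_a$ as in \eqref{eq:entrance}, and $c_i(a)=0$ otherwise. Then $c_i(a)\leq a\check\nu(\Omega^i_-)\leq Ce^{-Q|a|}$. Since $J=c\cL$, we have on $\Omega^i_+$
$$
\sum_ac_i(a)\,a\nu=\varrho_i\lambda,\qquad
\varrho_i(\xi)=c\int_{\Omega^i_-\cap B}e^{2Q(\eta|\xi)}\,d\lambda(\eta).
$$
The function $\varrho_i$ is smooth and positive on $\Omega^i_+$, so \eqref{eq:lebesgue} holds with $\vartheta_i=\theta_i/\varrho_i$.
\end{proof}

\section{A boundary function from the discrete series}\label{sec:series}

This section does not involve the random walk. On functions with values in a representation, isometries act by $(gu)(\eta)=g\cdot u(g^{-1}\eta)$. Every finite-dimensional representation is given a Hermitian norm invariant under the stabilizer of $o$.

\begin{proposition}\label{prop:series}
Suppose that $X$ is not a real hyperbolic space. There are a finite-dimensional complex representation $V$ of $\Isom(X)$ and a nonzero smooth function $u:B\to V^*$ such that, for all $g\in\Isom(X)$ and $f\in C^2(B;V)$,
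\begin{gather}
\|g\|_{V}\leq Ce^{(Q/2+1)|g|},\label{eq:growth}\\
\left|\int_B\langle f,g^{-1}u\rangle\,d\lambda\right|\leq Ce^{-(Q+1)|g|/2}\,\|f\|_{C^2}.\label{eq:decay}
\end{gather}
\end{proposition}

The identity component $G$ of $\Isom(X)$ has finite index, and every component contains an isometry fixing $o$. It is thus enough to prove the proposition for $G$ and then induce the representation. We refer to Knapp \cite[Chapters~VII and~VIII]{Kna86} for the standard facts on principal series used below.

Let $K$ be the stabilizer of $o$ in $G$, and let $(a_t)$ be a one-parameter group of transvections with $|a_t|=|t|$. Let $P=M\{a_t\}N$ be the corresponding minimal parabolic subgroup, so that $B=G/P$, and let $\bar N$ be opposite to $N$. The group $M$ is compact and connected. Write $\bar n=\exp(Y_1+Y_2)$, where $Y_j$ lies in the eigenspace $\bar{\mathfrak n}_j$ of $\operatorname{Ad}(a_t)$ with eigenvalue $e^{-jt}$. Put $|\bar n|_*=|Y_1|+|Y_2|^{1/2}$ and $\pr(\bar n)=Y_1$. The map $\pr:\bar N\to\bar{\mathfrak n}_1$ is a homomorphism. For a representation $\sigma$ of $M$ and $r\in\RR$, let $I(\sigma,r)$ be the space of smooth functions $\phi$ on $G$, with values in the space of $\sigma$, such that
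$$
\phi(gma_tn)=e^{-(Q/2+r)t}\sigma(m)^{-1}\phi(g).
$$
They satisfy $|\phi(k\bar n)|\leq C(1+|\bar n|_*)^{-Q-2r}\sup_K|\phi|$ for $k\in K$.

Take the Cartan subalgebra spanned by the generator of $(a_t)$ and a Cartan subalgebra $\mathfrak t$ of $\mathfrak m$. It has a real root $\beta$, which vanishes on $\mathfrak t$, and the generator of $(a_t)$ is the coroot $\beta^\vee$. Choose positive roots for which $\beta^\vee$ is dominant. Let $\rho$ and $\rho_M$ be the half-sums of positive roots for $G$ and $M$, and let $s_\beta$ be the reflection in $\beta$. Then $\rho=\rho_M+Q\beta/4$. If $\sigma$ is irreducible with highest weight $\varpi_\sigma$, then $I(\sigma,r)$ has infinitesimal character $\varpi_\sigma+\rho_M+r\beta/2$.

Define a weight $\varpi$ by the following table. It uses the usual coordinates for the root systems $A_n$, $C_{n+1}$ and $F_4$, which correspond to the complex, quaternionic and octonionic cases.
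$$
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c}
 &A_n&C_{n+1}&F_4\\ \hline
\beta&e_1-e_{n+1}&e_1+e_2&e_1\\
\rho&(\frac n2,\frac n2-1,\dots,-\frac n2)&(n+1,n,\dots,1)&\frac12(11,5,3,1)\\
\varpi&(n,-1,\dots,-1)&(2n+1,1,0,\dots,0)&(6,3,1,1)\\
\varpi+s_\beta\rho&(\frac n2,\frac n2-2,\dots,-\frac n2,\frac n2-1)&(n+1,-n,n-1,\dots,1)&\frac12(1,11,5,3)
\end{array}
$$
In each case $\varpi$ is dominant, $\varpi(\beta^\vee)=Q/2+1$, and $\gamma=\varpi+s_\beta\rho$ lies in the Weyl orbit of $\rho$. In particular, $\varpi$ belongs to the root lattice.

Let $V^*$ be the irreducible representation of $G$ with highest weight $\varpi$. The eigenvalues of $\beta^\vee$ on $V^*$ and on its dual $V$ have absolute value at most $Q/2+1$, which gives \eqref{eq:growth}. Let $\sigma$ be the irreducible representation of $M$ on the $N$-fixed vectors of $V^*$. The element $a_t$ multiplies these vectors by $e^{(Q/2+1)t}$. So each $\phi\in I(\sigma,1)$ defines a smooth function
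$$
u_\phi:B\to V^*,\qquad u_\phi(gP)=g\cdot\phi(g).
$$
The infinitesimal character of $I(\sigma,1)$ is $\gamma$, which is regular.

\begin{lemma}\label{lem:moments}
There is a nonzero $\phi\in I(\sigma,1)$ such that, for all $g\in G$,
$$
\mathcal I_0\phi(g):=\int_{\bar N}\phi(g\bar n)\,d\bar n=0,\qquad
\mathcal I_1\phi(g):=\int_{\bar N}\phi(g\bar n)\otimes\pr(\bar n)\,d\bar n=0.
$$
\end{lemma}

\begin{proof}
Both integrals converge, since $\phi(g\bar n)=O(|\bar n|_*^{-Q-2})$ and $\bar N$ has homogeneous dimension $Q$. Followed by right translation by a representative of $s_\beta$, the map $\mathcal I_0$ is the standard intertwining operator $I(\sigma,1)\to I(\sigma,-1)$. The two spaces contain each $K$-type with the same finite multiplicity. If $\mathcal I_0$ were injective, their $(\mathfrak g,K)$-modules would therefore be isomorphic.

We distinguish these modules by their $(\mathfrak g,K)$-cohomology with trivial coefficients, computed in Borel--Wallach \cite[Theorem~III.3.3]{BW00}. Let $w_M$ be the longest element of the Weyl group of $M$. For $M$ compact and connected, that theorem says the following. If $-w_M(\varpi_\sigma+\rho_M+r\beta/2)=w\rho$ for an element $w$ of the Weyl group, of length $l(w)$, then the cohomology of $I(\sigma,r)$ is nonzero exactly in degrees $l(w)$ and $l(w)+1$. Such a $w$ exists for $r=1$, because $\gamma$ and $-\rho$ lie in the Weyl orbit of $\rho$. For $r=-1$ the element is $s_\beta w$, whose length has the opposite parity. So the modules are not isomorphic, and $\ker\mathcal I_0\neq0$.

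Let $\phi\in\ker\mathcal I_0$. Since $\pr$ is a homomorphism, $\mathcal I_1\phi$ is right $\bar N$-invariant. A change of variables shows that it transforms under $M$ by $\sigma\otimes\bar{\mathfrak n}_1$, and that
$$
\mathcal I_1\phi(ga_t)=e^{-(Q/2+1)t}e^{Qt}e^{t}\,\mathcal I_1\phi(g)=e^{Qt/2}\,\mathcal I_1\phi(g).
$$
After right translation by a representative of $s_\beta$, the map $\mathcal I_1$ thus sends $\ker\mathcal I_0$ equivariantly into a finite sum of spaces $I(\sigma',0)$. Their infinitesimal characters are fixed by $s_\beta$, whereas $\gamma$ is regular. Hence $\mathcal I_1$ vanishes on $\ker\mathcal I_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:series}]
Take $\phi$ from Lemma~\ref{lem:moments} and put $u=u_\phi$. Write $g=k_1a_{-t}k_2$ with $k_1,k_2\in K$ and $t=|g|$. Replacing $f$ by $k_2f$, we may assume that $k_2=e$. Let $\tilde f(k)$ be the restriction of the functional $k^{-1}f(kP)$ to the space of $\sigma$, and extend $\tilde f$ to $G$ by the transformation rule of $I(\sigma^*,-1)$. Up to the normalization of Haar measure,
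\begin{align*}
\int_B\langle f,g^{-1}u\rangle\,d\lambda
&=\int_K\langle\tilde f(k),\phi(gk)\rangle\,dk
=\int_{\bar N}\langle\tilde f(\bar n),\phi(k_1a_{-t}\bar n)\rangle\,d\bar n\\
&=e^{-(Q/2-1)t}\int_{\bar N}\langle\tilde f(a_t\bar na_{-t}),\phi(k_1\bar n)\rangle\,d\bar n.
\end{align*}
There is a linear map $T$ on $\bar{\mathfrak n}_1$ such that
$$
|\tilde f(\bar n)-\tilde f(e)-T\pr(\bar n)|\leq C\|f\|_{C^2}|\bar n|_*^{3/2}\qquad(\bar n\in\bar N).
$$
This follows from Taylor's formula when $|\bar n|_*\leq1$, and from the boundedness of $\tilde f$ on $\bar N$ otherwise. By Lemma~\ref{lem:moments}, the constant and linear terms contribute nothing to the last integral. That integral is therefore at most
$$
Ce^{-3t/2}\|f\|_{C^2}\int_{\bar N}|\bar n|_*^{3/2}(1+|\bar n|_*)^{-Q-2}\,d\bar n\leq Ce^{-3t/2}\|f\|_{C^2}
$$
in absolute value, which proves \eqref{eq:decay}.
\end{proof}

\section{An equivariant Fredholm alternative for the geodesic flow}\label{sec:fredholm}

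In this section and the next, we assume that $X$ is not a real hyperbolic space and that $\nu$ is not singular. Then $\Gamma$ is cocompact by Proposition~\ref{prop:current}. Fix $V$ and $u$ as in Proposition~\ref{prop:series}.

\subsection*{The Hilbert module}
Give $v\in SX$ the coordinates $(\eta,\xi,t)$, where $\eta$ and $\xi$ are its backward and forward endpoints and $t=d(o,p)-2(p|\eta)$ for its base point $p$. The flow translates $t$. These coordinates make $SX$ an open subset of the product of $B$, with variable $\xi$, and $Y=B\times\RR$, with variables $(\eta,t)$. Isometries act diagonally on this product, with
$$
g(\eta,t)=\bigl(g\eta,\ t+2(g^{-1}|\eta)-|g|\bigr).
$$
For $W\in C_c^\infty(SX;V)$, put $U_\tau W=W\circ\varphi_\tau$. These operators commute with $\Gamma$.

Choose $\psi\in C_c^\infty(SX)$ such that the translates $\psi_x=\psi\circ x^{-1}$, $x\in\Gamma$, sum to $1$. Choose $r_0>1+\delta$ such that all base points of $\supp\psi$ lie within distance $r_0$ of $o$. Put $R=2r_0+\delta$, let $R'$ be given by Lemma~\ref{lem:sweep}, and abbreviate $\chi_z=\chi^R_z$ and $\chi'_z=\chi^{R'}_z$. Put $\kappa=5Q/2+1$ and fix an integer $s\geq\kappa+1$. The Sobolev spaces $H^s(B)$ and $H^s(Y)$ then embed in $C^2$.

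Let $H^{-s}(B)$ be the dual of $H^s(B)$; it contains all finite measures. Form the Hilbert spaces
$$
\cK_0=H^{-s}(B)\otimes H^s(Y)\otimes V,\qquad \cK=\ell^2(\Gamma)\otimes\cK_0.
$$
An element of $\cK_0$ is an $H^s$-function of $(\eta,t)$ whose values are $V$-valued distributions in $\xi$. Multiplication by a smooth function on $B\times Y$ is bounded on $\cK_0$ in terms of its $C^{2s}$-norm. An isometry acts on $\cK_0$ through its actions on the three factors. If $W\in C_c^\infty(SX;V)$ and $z\in\Gamma$, we write $W\,z\nu\in\cK_0$ for the product of $W$ with the measure $z\nu$ in the variable $\xi$. Define
$$
jW=(\chi'_z\,\psi\,W\,z\nu)_{z\in\Gamma}\in\cK,\qquad
\mathbf jW=\bigl(j(x^{-1}W)\bigr)_{x\in\Gamma}\in\ell^2(\Gamma;\cK).
$$
Here $\chi'_z$ is a function of $\xi$. The first family is square-summable because $\chi_z'\,z\nu\leq Ce^{-Q|z|}\lambda$, and the second has finite support. Let $\cE$ be the closure of the range of $\mathbf j$. It is invariant under the unitary action of $\Gamma$ by left translation in $x$, so it is a Hilbert $\Gamma$-module.

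Define $\mathsf F:\cK\to\cK$ by $(\mathsf Fv)_z=\chi_z\sum_i\theta_i\sum_aF_i(z,a)v_a$. Lemma~\ref{lem:sweep}, the Cauchy--Schwarz inequality and the convergence of $\sum_ae^{-2Q|a|}$ give
\begin{equation}\label{eq:F}
\|(\mathsf Fv)_z\|\leq Ce^{-Q|z|}\|v\|,\qquad (\mathsf FjW)_z=\chi_z\,\psi\,W\,z\nu.
\end{equation}

\begin{lemma}\label{lem:functional}
There is a nonzero bounded linear functional $\Lambda$ on $\cE$ such that
$$
\Lambda(\mathbf jW)=\int_{SX}\langle W(\eta,\xi,t),u(\eta)\rangle\,d\cL(\eta,\xi)\,dt.
$$
It satisfies $\Lambda(\mathbf jU_\tau W)=\Lambda(\mathbf jW)$ for all $\tau$.
\end{lemma}

\begin{proof}
The integral is flow-invariant, and it is not identically zero because $u\neq0$. By the invariance of $\cL$, it equals
$$
\sum_{x\in\Gamma}\int_{SX}\psi\,\langle x^{-1}W,x^{-1}u\rangle\,d\cL\,dt.
$$
Identity \eqref{eq:lebesgue} gives $\|\psi W\lambda\|_{\cK_0}\leq C\|jW\|$. The density of $\cL$ is smooth near $\supp\psi$, so the function
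$$
\eta\longmapsto\iint\psi\,W\,e^{2Q(\eta|\xi)}\,d\lambda(\xi)\,dt
$$
has $C^2$-norm at most $C\|jW\|$. Apply this to $x^{-1}W$ and use \eqref{eq:decay}. The integral is then bounded by
$$
C\sum_xe^{-(Q+1)|x|/2}\|j(x^{-1}W)\|\leq C\|\mathbf jW\|.\qedhere
$$
\end{proof}

\subsection*{The action of the flow}
We use two properties of the von Neumann dimension $\dim_\Gamma$; see L\"uck \cite[Chapter~1]{Luck02}. The closure of the image of a module under a bounded equivariant operator has dimension at most that of the module. An injective bounded equivariant endomorphism of a module of finite dimension has dense range.

\begin{lemma}\label{lem:flow}
There are $\tau_0\geq1$ and $\varepsilon>0$ with the following properties.
\begin{enumerate}
\item For $\tau\geq\tau_0$, the map $\mathbf jW\mapsto\mathbf jU_\tau W$ extends to a bounded equivariant operator $U_\tau$ on $\cE$. It is strongly continuous in $\tau$, and $\|U_\tau\|\leq Ce^{\kappa\tau}$.
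\item Let $b$ be a function on $[\tau_0,\infty)$ with $\int|b|e^{\kappa\tau}d\tau<\infty$ and $\int|b|e^{-\tau}d\tau<\varepsilon$, and put $T=\int b(\tau)U_\tau\,d\tau$. If $I-T$ is injective on $\cE$, then it has dense range.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $W=\sum_y\psi_yW$, we have
\begin{equation}\label{eq:split}
j(U_\tau W)_z=\sum_{y\in\Gamma}\chi_z'\,\psi\cdot U_\tau\,y\bigl[\psi\,(y^{-1}W)\,y^{-1}z\nu\bigr].
\end{equation}
Suppose that $\chi_z'\psi\,U_\tau\psi_y$ is nonzero at $(\eta,\xi,t)$. The geodesic from $\eta$ to $\xi$ then passes within $r_0$ of $o$ and, a time $\tau$ later, within $r_0$ of $y$. So
$$
\bigl||y|-\tau\bigr|\leq2r_0,\qquad (y|\eta)\leq2r_0,\qquad (o|\xi)_y\leq2r_0,\qquad (z|\xi)\leq R'+1.
$$
Put $\tau_0=4r_0+R'+2\delta+2$. For $\tau\geq\tau_0$, implication \eqref{eq:gromov} gives $(z|\xi)_y\leq R$. Hence
$$
\chi_y(\eta)=\chi_{y^{-1}}(y^{-1}\xi)=\chi_{y^{-1}z}(y^{-1}\xi)=1,
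$$
and these three factors can be inserted in \eqref{eq:split}. The same is true of $\chi(t)$, where $\chi\in C_c^\infty(\RR)$ equals $1$ on $[-r_0,r_0]$. By \eqref{eq:F}, we obtain
\begin{equation}\label{eq:transfer}
(\mathbf jU_\tau W)_x=\sum_{y:\,||y|-\tau|\leq2r_0}T_{y,\tau}(\mathbf jW)_{xy},\qquad
T_{y,\tau}=\mathsf M\,(S_y\otimes E_y\otimes D_{y,\tau}\otimes y)\,\mathsf F.
\end{equation}
Here $(\mathsf Mv)_z=\chi_z'\psi v_z$ is a fixed bounded operator on $\cK$, the operator $S_y$ is left translation on $\ell^2(\Gamma)$, and the last tensor factor is the action of $y$ on $V$. The operator $E_y$ on $H^{-s}(B)$ is the transpose of $f\mapsto\chi_{y^{-1}}\cdot(f\circ y)$, and $D_{y,\tau}$ acts on $H^s(Y)$ by
$$
D_{y,\tau}f(\eta,t)=\chi_y(\eta)\,\chi(t)\,f\bigl(y^{-1}\eta,\ t+\tau-|y|+2(y|\eta)\bigr).
$$

Lemma~\ref{lem:contraction} applies to $y$ on $\supp\chi_{y^{-1}}$ and to $y^{-1}$ on $\supp\chi_y$. The Jacobians of both maps are at least $e^{-Q|y|}$. The chain rule therefore gives
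\begin{equation}\label{eq:norms}
\|E_y\|\leq Ce^{Q|y|/2},\qquad\|D_{y,\tau}\|\leq Ce^{Q|y|/2}.
\end{equation}
With \eqref{eq:growth}, this yields $\|T_{y,\tau}\|\leq Ce^{(3Q/2+1)\tau}$. The sum in \eqref{eq:transfer} has at most $Ce^{Q\tau}$ terms, which proves the bound in (1). Strong continuity holds on the range of $\mathbf j$, and hence on $\cE$.

For (2), write $\|\cdot\|_{\ess}$ for the distance to the compact operators. On a Hilbert space, $\|S\|_{\ess}$ is the supremum of $\limsup\|Sf_m\|$ over weakly null sequences of unit vectors. Let $b_y$ be the restriction of $b$ to the interval $||y|-\tau|\leq2r_0$, and put $D_y=\int b_y(\tau)D_{y,\tau}\,d\tau$. We claim that
\begin{equation}\label{eq:essential}
\|E_y\|_{\ess}\leq Ce^{(Q/2-s)|y|},\qquad\|D_y\|_{\ess}\leq Ce^{(Q/2-s)|y|}\|b_y\|_1.
\end{equation}
A weakly null sequence of unit vectors $f_m$ in $H^s$ tends to zero locally in $H^{s-1}$. So in the derivatives of order at most $s$ of $\chi_{y^{-1}}\cdot(f_m\circ y)$, only the terms in which $s$ derivatives fall on $f_m$ can survive in the limit. Each of them contains $s$ first derivatives of $y$, and the first estimate follows. For the second, \eqref{eq:norms} allows us to assume that $b_y$ is smooth and supported in the same interval. Put $\tilde f_m(\eta,t)=\int b_y(\tau)f_m(\eta,t+\tau-|y|)\,d\tau$. This function has $H^s$-norm at most $\|b_y\|_1$, and both $\tilde f_m$ and $\partial_t\tilde f_m$ tend to zero locally in $H^{s-1}$. Now only the terms in which $s$ derivatives fall on the first variable of $\tilde f_m$ survive. Each contains $s$ first derivatives of $y^{-1}$, which proves the claim.

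Put $T_y=\int b_y(\tau)T_{y,\tau}\,d\tau$. By \eqref{eq:F}, the operator $\mathsf F$ is the norm limit of its compositions with the projections onto finitely many coordinates $z$. Also $\|E\otimes D\|_{\ess}\leq\|E\|_{\ess}\|D\|+\|E\|\|D\|_{\ess}$. Hence \eqref{eq:growth}, \eqref{eq:norms} and \eqref{eq:essential} give $\|T_y\|_{\ess}\leq Ce^{(3Q/2+1-s)|y|}\|b_y\|_1$. Summing over $y$, we find
$$
\sum_y\|T_y\|\leq C\int|b|e^{\kappa\tau}d\tau<\infty,\qquad
\sum_y\|T_y\|_{\ess}\leq C\int|b|e^{(\kappa-s)\tau}d\tau<C\varepsilon.
$$
The constant does not depend on $b$, so we can fix $\varepsilon$ with $C\varepsilon<1$. We can then write $T_y=T'_y+T''_y$, where $\sum\|T_y'\|<1$, each $T''_y$ has finite rank, and only finitely many $T_y''$ are nonzero.

Define equivariant operators on $\ell^2(\Gamma;\cK)$ by $(T'w)_x=\sum_yT'_yw_{xy}$ and $(T''w)_x=\sum_yT''_yw_{xy}$. Then $\|T'\|<1$, and $T''$ takes values in $\ell^2(\Gamma;\cK')$ for a finite-dimensional subspace $\cK'\subset\cK$. Let $\Pi_\cE$ be the orthogonal projection onto $\cE$. On $\cE$ we have $T=\Pi_\cE T'+\Pi_\cE T''$, and so
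$$
I-T=(I-\Pi_\cE T')(I-S),\qquad S=(I-\Pi_\cE T')^{-1}\Pi_\cE T''.
$$
The closure $\cE'$ of $S\cE$ has $\dim_\Gamma\cE'<\infty$ and is preserved by $I-S$. If $I-T$ is injective, so is $I-S$, and then $(I-S)\cE'$ is dense in $\cE'$. Since $w=(I-S)w+Sw$, the range of $I-S$ is dense in $\cE$. The same follows for $I-T$.
\end{proof}

\begin{proposition}\label{prop:existence}
There is a nonzero $w\in\cE$ with $U_\tau w=w$ for all $\tau\geq\tau_0$.
\end{proposition}

\begin{proof}
We choose the weight $b$ so that every fixed vector of $T$ is fixed by the flow. Put $k=\kappa+1$, and consider the following measures on $[0,\infty)$:
$$
\mathsf e=ke^{-kt}\,dt,\qquad \mathsf p=\frac{1-e^{-kt}}t\,dt.
$$
Their Laplace transforms at $z>0$ are $k/(z+k)$ and $\log(1+k/z)$. Hence $\delta_0-\mathsf e=\exp_*(-\mathsf p)$, where $\delta_0$ is the Dirac mass and $\exp_*$ is the exponential for convolution. For $\tau_1\geq\tau_0$, define $b$ by
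$$
\delta_0-b=\exp_*(\mathsf p|_{[0,\tau_1]})*(\delta_0-\mathsf e)=\exp_*(-\mathsf p|_{(\tau_1,\infty)}).
$$
The last expression shows that $b$ is a function supported in $[\tau_1,\infty)$, with $\int|b|e^{-\tau}d\tau\leq\exp(e^{-\tau_1})-1$. This is less than $\varepsilon$ for large $\tau_1$. The middle expression shows that $\int b=1$, and that $b$ belongs to the convolution algebra $\mathfrak A$ of measures on $[0,\infty)$ for which $e^{\kappa\tau}$ is integrable. It also shows that $\delta_0-b$ and $\delta_0-\mathsf e$ differ by an invertible factor in $\mathfrak A$.

Since $\int b=1$, the functional $\Lambda$ of Lemma~\ref{lem:functional} annihilates the range of $I-T$. By Lemma~\ref{lem:flow}, there is $w\neq0$ with $Tw=w$. The algebra $\mathfrak A$ acts on continuous functions $f:[\tau_0,\infty)\to\cE$ of growth $O(e^{\kappa\tau})$ by $(\mathsf m\cdot f)(\tau)=\int f(\tau+t)\,d\mathsf m(t)$. The function $f(\tau)=U_\tau w$ is annihilated by $\delta_0-b$, and hence by $\delta_0-\mathsf e$. This means that
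$$
f(\tau)=ke^{k\tau}\int_\tau^\infty e^{-kt}f(t)\,dt.
$$
Differentiating, we see that $f$ is constant. Its value is $\int bf=Tw=w$.
\end{proof}

\section{Vanishing of invariant vectors}\label{sec:vanishing}

We keep the assumptions of Section~\ref{sec:fredholm} and prove the opposite of Proposition~\ref{prop:existence}.

\begin{proposition}\label{prop:vanishing}
If $w\in\cE$ satisfies $U_\tau w=w$ for all $\tau\geq\tau_0$, then $w=0$.
\end{proposition}

The algebraic input is the main theorem of Boschheidgen--Jaikin-Zapirain \cite{BJZ}, which we state for $1\times1$ matrices. Let $R_g$ denote the right regular representation.

\begin{theorem}[Boschheidgen--Jaikin-Zapirain]\label{thm:BJZ}
Let $\Gamma$ be a sofic group, let $\pi:\Gamma\to\mathrm{GL}(V)$ be a finite-dimensional complex representation, and let $\sum c_gg\in\CC\Gamma$. Then
$$
\dim_\Gamma\ker\Bigl(\sum c_gR_g\otimes\pi(g)\Bigr)=\dim V\cdot\dim_\Gamma\ker\Bigl(\sum c_gR_g\Bigr),
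$$
where the operators act on $\ell^2(\Gamma)\otimes V$ and on $\ell^2(\Gamma)$.
\end{theorem}

A function $h$ on $\Gamma$ is {\em harmonic} if $h(z)=\sum_g\mu(g)h(zg)$ for all $z$.

\begin{lemma}\label{lem:liouville}
A harmonic function $h:\Gamma\to V$ with $\sum_z|z^{-1}h(z)|^2<\infty$ is zero.
\end{lemma}

\begin{proof}
The group $\Gamma$ is finitely generated and linear, so it is residually finite and in particular sofic. By the maximum principle, $I-\sum\mu(g)R_g$ is injective on $\ell^2(\Gamma)$. By Theorem~\ref{thm:BJZ}, so is its twist $I-\sum\mu(g)R_g\otimes g$. The function $z\mapsto z^{-1}h(z)$ lies in the kernel of the twist.
\end{proof}

\subsection*{The distributions attached to an invariant vector}
For $z\in\Gamma$, let $O_z\subset SX$ be the open set on which $(z|\xi)_p<r_0$, where $p$ is the base point. Along every orbit of the flow, $(z|\xi)_p$ decreases to zero. So $O_z$ is forward invariant, and it contains $\varphi_\tau Z$ for every compact $Z$ and all large $\tau$. For $w\in\cE$, put
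\begin{equation}\label{eq:wz}
w^z=\sum_{x\in\Gamma}x\bigl[(\mathsf Fw_x)_{x^{-1}z}\bigr]\qquad\text{on }O_z.
\end{equation}
The term indexed by $x$ is supported in $\supp\psi_x$. Thus the sum is locally finite, and the distribution $w^z$ depends continuously on $w$. On $O_z\cap\supp\psi_x$ we have $(z|\xi)_x\leq2r_0\leq R$, so \eqref{eq:F} gives $(\mathbf jW)^z=W\,z\nu$. By density, the following identities hold for all $w\in\cE$ and $\tau\geq\tau_0$:
\begin{gather}
w^z=\sum_g\mu(g)w^{zg}\ \text{ on the common domain},\qquad (U_\tau w)^z=U_\tau w^z\ \text{ on }O_z,\label{eq:identities}\\
\bigl((U_\tau w)_x\bigr)_{x^{-1}z}=\chi'_{x^{-1}z}\,\psi\cdot x^{-1}U_\tau w^z\qquad\text{if }\varphi_\tau(\supp\psi_x)\subset O_z.\label{eq:coordinates}
\end{gather}

From now on, let $w$ be as in Proposition~\ref{prop:vanishing}. By \eqref{eq:coordinates}, it suffices to prove that every $w^z$ is zero. By \eqref{eq:identities}, $w^z$ extends to a flow-invariant distribution on $SX$, equal to $U_\tau w^z$ on any relatively compact open set once $\tau$ is large. The extension is harmonic in $z$, belongs locally to $\cK_0$ and does not depend on $t$. For $f\in C^\infty(B)$ and $\eta\notin\supp f$, we may therefore evaluate it at $\eta$ and pair it with $f$ in the variable $\xi$. Denote the result by $w^z_\eta(f)\in V$.

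\begin{lemma}\label{lem:local}
For each $r>0$ there is a nonnegative function $\omega\in\ell^2(\Gamma)$ with the following property. Let $x,z\in\Gamma$, $\eta,\eta'\in B$ and $f\in C^\infty(B)$. If $(z|\xi)_x$, $(\eta|\xi)_x$ and $(\eta'|\xi)_x$ are at most $r$ for all $\xi\in\supp f$, then
\begin{align*}
|x^{-1}w^z_\eta(f)|&\leq\omega(x)\,e^{-Qd(x,z)}\,\|f\circ x\|_{H^s},\\
|x^{-1}(w^z_\eta(f)-w^z_{\eta'}(f))|&\leq\omega(x)\,e^{-Qd(x,z)}\,\|f\circ x\|_{H^s}\dist(x^{-1}\eta,x^{-1}\eta').
\end{align*}
\end{lemma}

\begin{proof}
We take $\omega(x)=C\sum_{|y|\leq C}\|w_{xy}\|$ with $C$ depending only on $r$. By equivariance, we may assume that $x=e$. Choose $t_1$ so large that, whenever $(\eta|\xi)\leq r$, the base point $p$ of $(\eta,\xi,t_1)$ satisfies $(o|\xi)_p\leq1$ and $d(o,p)>r+1+2\delta$. These vectors form a compact set. Let $\Psi\in C_c^\infty(SX)$ equal $1$ near it. If also $(z|\xi)\leq r$, then \eqref{eq:gromov} gives $(z|\xi)_p\leq1+\delta<r_0$, so the vector lies in $O_z$. Hence $w^z_\eta(f)$ and $w^z_{\eta'}(f)$ can be computed at $t=t_1$ from the product of $\Psi$ with the sum in \eqref{eq:wz}. By \eqref{eq:F}, this product has $\cK_0$-norm at most $Ce^{-Q|z|}\sum_{|y|\leq C}\|w_y\|$. Both estimates follow from the embedding $H^s(Y)\subset C^1(Y)$.
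\end{proof}

We shall use the Cauchy--Schwarz inequality in the following form. If $\omega\in\ell^2(\Gamma)$ and $r$ is fixed, then
\begin{equation}\label{eq:critical}
\epsilon(\tau):=e^{-Q\tau/2}\sum_{||y|-\tau|\leq r}\omega(y)\leq C\Bigl(\sum_{|y|\geq\tau-r}\omega(y)^2\Bigr)^{1/2}\longrightarrow0\qquad(\tau\to\infty).
\end{equation}
The exponent $Q/2+1$ in \eqref{eq:growth} is the largest one for which the two estimates below reduce to \eqref{eq:critical}.

\begin{lemma}\label{lem:constant}
The vector $w^z_\eta(f)$ does not depend on $\eta\notin\supp f$.
\end{lemma}

\begin{proof}
Fix $z$, $f$ and $\eta,\eta'\notin\supp f$. Constants may depend on these data, but not on the large parameter $\tau$. Write $f=\sum_yf_y$, where $f_y(\xi)=f(\xi)\psi_y(\eta,\xi,\tau)$. For $\xi\in\supp f$ and large $\tau$, the base point $p$ of $(\eta,\xi,\tau)$ satisfies $|d(o,p)-\tau|\leq C$ and $(o|\xi)_p\leq1$. So for $\xi\in\supp f_y$ we have $||y|-\tau|\leq C$ and $(o|\xi)_y\leq1+r_0$. By \eqref{eq:gromov}, the products
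$$
(z|\xi)_y,\quad(\eta|\xi)_y,\quad(\eta'|\xi)_y,\quad(\eta|y),\quad(\eta'|y)
$$
are bounded as well. Lemma~\ref{lem:contraction} gives $\dist(y^{-1}\eta,y^{-1}\eta')\leq Ce^{-\tau}$. It also gives $\|f_y\circ y\|_{H^s}\leq C$, since $f_y\circ y$ is the product of $f\circ y$ with a slice of the fixed function $\psi$. By \eqref{eq:growth} and Lemma~\ref{lem:local},
$$
|w^z_\eta(f)-w^z_{\eta'}(f)|\leq C\sum_{||y|-\tau|\leq C}e^{(Q/2+1)\tau}\,\omega(y)\,e^{-Q\tau}\,e^{-\tau}=C\epsilon(\tau).
$$
This tends to zero by \eqref{eq:critical}.
\end{proof}

Thus the distributions $w^z_\eta$ on $B\setminus\{\eta\}$ glue to one $V$-valued distribution on $B$, which we again call $w^z$. For each $f\in C^\infty(B)$, the function $h_f(z)=w^z(f)$ is harmonic. Split $f\circ x$ by a fixed partition of unity into two pieces, each vanishing near some point. The first estimate of Lemma~\ref{lem:local} then gives, for each $r$ and a suitable $\omega\in\ell^2(\Gamma)$,
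\begin{equation}\label{eq:local}
|x^{-1}w^z(f)|\leq\omega(x)\,e^{-Qd(x,z)}\,\|f\circ x\|_{H^s}\qquad\text{if }(z|\xi)_x\leq r\text{ on }\supp f.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:vanishing}]
Taking $x=z$ and $f=1$ in \eqref{eq:local}, we get $|z^{-1}h_1(z)|\leq\omega(z)$. Lemma~\ref{lem:liouville} shows that
\begin{equation}\label{eq:mass}
w^z(1)=0\qquad(z\in\Gamma).
\end{equation}

Now fix $f\in C^\infty(B)$. Let $m$ be a large integer and let $m\leq|z|\leq m+L$. Let $\zeta\in B$ be the endpoint of the ray from $o$ through $z$. Choose $x_0=e,x_1,\dots,x_m=z$ in $\Gamma$ such that, for $i<m$, the point $x_io$ is within $r_0$ of the point of $[o,zo]$ at distance $i$ from $o$. Then $(o|z)_{x_i}\leq r_0$ and $(o|\zeta)_{x_i}\leq r_0$. Put
$$
\sigma_{-1}=0,\qquad\sigma_i(\xi)=\chi_{x_i^{-1}z}(x_i^{-1}\xi),\qquad f_i=(f-f(\zeta))(\sigma_i-\sigma_{i-1})\qquad(0\leq i\leq m).
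$$
Since $\sigma_m=1$, equation \eqref{eq:mass} gives $h_f(z)=\sum_{i=0}^mw^z(f_i)$.

The distances $d(x_{i-1},x_i)$ are bounded. So $(z|\xi)_{x_i}\leq C$ on $\supp f_i$, and $(\sigma_i-\sigma_{i-1})\circ x_i$ has bounded derivatives. If $(o|\xi)_{x_i}>r_0+\delta$, then hyperbolicity gives $(z|\xi)_{x_i}\leq r_0+\delta\leq R$, and so $\sigma_i(\xi)=1$. The same holds with $i-1$ in place of $i$ when $i\geq1$. It follows that $(o|\xi)_{x_i}\leq C$ on $\supp f_i$. Lemma~\ref{lem:contraction}, applied to $x_i$ on a set containing $x_i^{-1}\supp f_i$ and $x_i^{-1}\zeta$, now gives $\|f_i\circ x_i\|_{H^s}\leq Ce^{-i}$. By \eqref{eq:growth} and \eqref{eq:local},
$$
|h_f(z)|\leq C\sum_{i=0}^me^{(Q/2+1)i}\,\omega(x_i)\,e^{-Q(m-i)}\,e^{-i}.
$$
A given element of $\Gamma$ occurs as $x_i$ for at most $Ce^{Q(m-i)}$ choices of $z$. Therefore
$$
e^{-Qm}\sum_{m\leq|z|\leq m+L}|h_f(z)|\leq C\sum_{i=0}^me^{-Q(m-i)}\epsilon(i),
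$$
which tends to zero as $m\to\infty$ by \eqref{eq:critical}.

Finally, fix $x\in\Gamma$ and stop the walk from $x$ when it leaves the finite set $\{|z|<m\}$. Since $h_f$ is harmonic, \eqref{eq:bounds} gives
$$
|h_f(x)|\leq\sum_{m\leq|z|\leq m+L}F(x,z)\,|h_f(z)|\leq Ce^{Q|x|}e^{-Qm}\sum_{m\leq|z|\leq m+L}|h_f(z)|\longrightarrow0.
$$
So $w^x=0$ for every $x$, and $w=0$.
\end{proof}

\section{Real hyperbolic spaces}\label{sec:real}

We adapt the dimension count of Bogachev \cite{Bog26}. The group $\Gamma$ need not contain a subgroup acting cocompactly on a hyperplane, so we fix a hyperplane and average over all translates of $\Gamma$. We use the following statement from \cite[Lemma~5.1]{Bog26}.

\begin{lemma}[Bogachev]\label{lem:injectivity}
Let $f\in L^1(\RR^d)$, $d\geq1$, have bounded support. If $\int f(y)|x-y|^{-2d}\,dy$ vanishes for almost all $x$ outside some ball, then $f=0$.
\end{lemma}

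\begin{proposition}\label{prop:real}
If $X=\HH^n_\RR$, then $\nu$ is singular.
\end{proposition}

\begin{proof}
Suppose not, so that Proposition~\ref{prop:current} applies. Put $G=\Isom(X)$. Let $\Pi$ be a hyperplane through $o$, and let $\Omega_\pm$ be the components of $B\setminus\partial\Pi$. The identity component $H$ of the stabilizer of $\Pi$ is unimodular. The nearest point projection $\pi:\Omega_+\to\Pi$ is an $H$-equivariant diffeomorphism. Pulling back the volume of $\Pi$ gives an $H$-invariant measure $m$ on $\Omega_+$ with $\lambda|_{\Omega_+}\leq Cm$.

Put $\mathcal A=\{a\in G:d(ao,\Pi)\leq L\}$, so that $H\backslash\mathcal A$ is compact. For $a\in\mathcal A$, let $k_a$ be the density of $a\nu|_{\Omega_+}$ with respect to $m$. Then $\int k_a\,dm\leq1$ and $k_{ha}=k_a\circ h^{-1}$ for $h\in H$. Moreover $k_a(\xi)\leq Ce^{-Qd(a,\pi\xi)}$. Indeed, $a\nu\leq Ca\lambda$, and by $H$-invariance it suffices to check this bound for the density of $a\lambda$ at the point with $\pi\xi=o$. There $(a|\xi)$ is bounded and \eqref{eq:visual} applies.

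For $g\in G$, put $A_g=g\Gamma\cap\mathcal A$. The hyperplane has volume entropy $Q-1$, so $\sum_{a\in A_g}k_a\leq C$. By Schur's test, the operator
$$
T_g:L^2(\Omega_+,m)\to\ell^2(A_g),\qquad T_gf(a)=\int_{\Omega_+}f\,d(a\nu),
$$
is bounded.

It is also injective. Translating the case of equality in \eqref{eq:entrance} by $g$, and using $gJ=c\cL$, we get $c\cL=\sum_{a\in A_g}\alpha_a\otimes a\nu$ on $\Omega_-\times\Omega_+$ for certain measures $\alpha_a$. Let $T_gf=0$. For compact $Z\subset\Omega_-$, the function $1_Z\otimes f$ is $\cL$-integrable, and its integral is $c^{-1}\sum_a\alpha_a(Z)T_gf(a)=0$. In stereographic coordinates with $\infty\in\Omega_-$, the set $\Omega_+$ is bounded and $\cL$ is a multiple of $|x-y|^{-2(n-1)}dx\,dy$. Lemma~\ref{lem:injectivity} gives $f=0$.

Hence the factor $S_g$ in the polar decomposition $T_g=S_g|T_g|$ is an isometry. For $a\in A_g$, put
$$
e_a=S_g^*\delta_a=\lim_{\epsilon\downarrow0}(T_g^*T_g+\epsilon)^{-1/2}k_a.
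$$
Since $g\Gamma=a\Gamma$, this vector depends only on $a\in\mathcal A$. It is measurable in $a$ and satisfies $\|e_a\|\leq1$ and $e_{ha}=e_a\circ h^{-1}$. We have $\sum_{a\in A_g}|\langle f,e_a\rangle|^2=\|f\|^2$ for all $f$. Fix $D\subset\Omega_+$ with $0<m(D)<\infty$. Summing over an orthonormal basis of $L^2(D,m)$ gives
$$
\sum_{a\in A_g}\|1_De_a\|^2=\infty\qquad\text{for every }g.
$$
Integrating over $G/\Gamma$, we get $\int_{\mathcal A}\|1_De_a\|^2\,da=\infty$. On the other hand, $H$ acts transitively on $\Omega_+$ with compact stabilizers, so for suitably normalized Haar measures
$$
\int_{\mathcal A}\|1_De_a\|^2\,da=\int_{H\backslash\mathcal A}\int_H\|1_De_{ha}\|^2\,dh\,da
=m(D)\int_{H\backslash\mathcal A}\|e_a\|^2\,da<\infty.
$$
This is a contradiction.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For real hyperbolic spaces this is Proposition~\ref{prop:real}. In the remaining cases, suppose that $\nu$ is not singular. Proposition~\ref{prop:existence} then gives a nonzero flow-invariant vector in $\cE$, and Proposition~\ref{prop:vanishing} says that there is none.
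\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lie}]
The group $G$ acts with finite kernel on its symmetric space $X$, and $G/P=\partial X$. The image of a Zariski dense discrete subgroup is discrete and nonelementary. Apply Theorem~\ref{thm:main} to the image of the measure, which has the same stationary measure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dimension}]
A lattice is geometrically finite with critical exponent $Q$, and $\lambda$ is a Patterson--Sullivan measure for it. For finitely supported admissible $\mu$, Gekhtman--Tiozzo \cite[Theorem~4.1]{GT} show that $h=Q\ell$ holds exactly when $\nu$ and $\lambda$ are equivalent. So Theorem~\ref{thm:main} gives $h<Q\ell$. In the visual metric $e^{-(\eta|\xi)}$, the boundary has Hausdorff dimension $Q$, while $\nu$ has dimension $h/\ell$ by Tanaka \cite{Tan19}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT07} V.~Baladi and M.~Tsujii, {\em Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms}, Ann. Inst. Fourier, 57 (2007), pp.~127--154.

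\bibitem{BPS12} B.~B\'ar\'any, M.~Pollicott, and K.~Simon, {\em Stationary measures for projective transformations: the Blackwell and Furstenberg measures}, J. Stat. Phys., 148 (2012), pp.~393--421.

\bibitem{Benard26} T.~B\'enard, {\em Proof of the singularity conjecture for discrete subgroups of $\mathrm{SL}_2(\RR)$}, arXiv:2609.17506, 2026.

\bibitem{BHM11} S.~Blach\`ere, P.~Ha\"issinsky, and P.~Mathieu, {\em Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. (4), 44 (2011), pp.~683--721.

\bibitem{BKL02} M.~Blank, G.~Keller, and C.~Liverani, {\em Ruelle--Perron--Frobenius spectrum for Anosov maps}, Nonlinearity, 15 (2002), pp.~1905--1973.

\bibitem{Bog26} N.~Bogachev, {\em Singularity of harmonic measures for hyperbolic lattices}, arXiv:2609.40357, 2026.

\bibitem{BW00} A.~Borel and N.~Wallach, {\em Continuous cohomology, discrete subgroups, and representations of reductive groups}, second ed., Amer. Math. Soc., 2000.

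\bibitem{BJZ} J.~Boschheidgen and A.~Jaikin-Zapirain, {\em Twisted $L^2$-Betti numbers of sofic groups}, arXiv:2201.03268, 2022.

\bibitem{Bou12} J.~Bourgain, {\em Finitely supported measures on $SL_2(\RR)$ which are absolutely continuous at infinity}, in Geometric aspects of functional analysis, Lecture Notes in Math. 2050, Springer, 2012, pp.~133--141.

\bibitem{DFG15} S.~Dyatlov, F.~Faure, and C.~Guillarmou, {\em Power spectrum of the geodesic flow on hyperbolic manifolds}, Anal. PDE, 8 (2015), pp.~923--1000.

\bibitem{FF03} L.~Flaminio and G.~Forni, {\em Invariant distributions and time averages for horocycle flows}, Duke Math. J., 119 (2003), pp.~465--526.

\bibitem{Fur71} H.~Furstenberg, {\em Random walks and discrete subgroups of Lie groups}, in Advances in probability and related topics, vol.~1, Dekker, 1971, pp.~1--63.

\bibitem{GT} I.~Gekhtman and G.~Tiozzo, {\em Entropy and drift for Gibbs measures on geometrically finite manifolds}, Trans. Amer. Math. Soc., 373 (2020), pp.~2949--2980.

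\bibitem{GHW18} C.~Guillarmou, J.~Hilgert, and T.~Weich, {\em Classical and quantum resonances for hyperbolic surfaces}, Math. Ann., 370 (2018), pp.~1231--1275.

\bibitem{GLJ93} Y.~Guivarc'h and Y.~Le~Jan, {\em Asymptotic winding of the geodesic flow on modular surfaces and continued fractions}, Ann. Sci. \'Ec. Norm. Sup\'er. (4), 26 (1993), pp.~23--50.

\bibitem{Kai94} V.~A. Kaimanovich, {\em Ergodicity of harmonic invariant measures for the geodesic flow on hyperbolic spaces}, J. Reine Angew. Math., 455 (1994), pp.~57--103.

\bibitem{KLP11} V.~A. Kaimanovich and V.~Le~Prince, {\em Matrix random products with singular harmonic measure}, Geom. Dedicata, 150 (2011), pp.~257--279.

\bibitem{KZ25} D.~M. Kim and A.~Zimmer, {\em A note on the singularity conjecture for infinite covolume discrete subgroups}, arXiv:2508.05756, 2025.

\bibitem{Kna86} A.~W. Knapp, {\em Representation theory of semisimple groups}, Princeton Univ. Press, 1986.

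\bibitem{KT} P.~Kosenko and G.~Tiozzo, {\em Singularity of harmonic measure for finitely supported random walks}, arXiv:2609.19115, 2026.

\bibitem{Luck02} W.~L\"uck, {\em $L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{MT18} J.~Maher and G.~Tiozzo, {\em Random walks on weakly hyperbolic groups}, J. Reine Angew. Math., 742 (2018), pp.~187--239.

\bibitem{NR98} G.~A. Niblo and M.~A. Roller, {\em Groups acting on cubes and Kazhdan's property (T)}, Proc. Amer. Math. Soc., 126 (1998), pp.~693--699.

\bibitem{RT21} A.~Randecker and G.~Tiozzo, {\em Cusp excursion in hyperbolic manifolds and singularity of harmonic measure}, J. Mod. Dyn., 17 (2021), pp.~183--211.

\bibitem{Sak26} K.~Sakamoto, {\em Singularity of harmonic measure on Poisson--Voronoi tessellations in hyperbolic spaces}, arXiv:2610.40067, 2026.

\bibitem{Tan19} R.~Tanaka, {\em Dimension of harmonic measures in hyperbolic spaces}, Ergodic Theory Dynam. Systems, 39 (2019), pp.~474--499.

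\end{thebibliography}

\end{document}
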